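\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\Gm}{G_{\mathbf m}}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\bo}{{\boldsymbol\omega}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Failure of the operator-valued Carleson--Hunt theorem]
{Failure of the Carleson--Hunt Theorem for Operator-valued Functions}
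\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Carleson--Hunt theorem does not extend to the full range
of noncommutative $L^p$-spaces. Let $\cR$ be the hyperfinite
$\mathrm{II}_1$ factor. We construct a function which belongs to
$L^p(\T;L^p(\cR))$ for every $p<4/3$ and whose Fourier partial sums, at
every point of the torus, remain unbounded after compression by any
nonzero projection. In particular, its Fourier series does not converge
bilaterally almost uniformly.

For $p<4/3$, the weak type $(p,p)$ maximal inequality fails already for
matrix-valued polynomials. The bilinear Hilbert transform is unbounded on
every H\"older triple of Schatten classes having an exponent below $4/3$.
On every Vilenkin group, divergence occurs for all $p<2$. The proof on the
torus combines Ramsey's theorem with a construction of orthogonal matrices
that become nearly of low rank when their rows are cut into intervals.
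\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection{Pointwise convergence of Fourier series on the torus}

By the theorems of Carleson \cite{Car} and Hunt \cite{Hunt}, the Fourier
partial sums $S_nf$ of a function $f\in L^p(\T)$ converge almost everywhere
whenever $p>1$. Kolmogorov \cite{Kol} had shown that they may diverge
everywhere when $p=1$.

For functions with values in a noncommutative space $L^p(\cM)$, there are
two versions of the convergence problem. The first treats $L^p(\cM)$ as a
Banach space and asks for convergence in norm at almost every point. Rubio
de Francia \cite{RdF86} raised it for the Schatten classes, and Hyt\"onen
and Lacey \cite{HL} answered it positively for all $1<p<\infty$. A recent
preprint \cite{UMD} extends their theorem to every UMD space.

The second version treats $L^\infty(\T)\overline\otimes\cM$ as a
noncommutative measure space, in which exceptional sets are projections of
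small trace. It asks whether $S_nf\to f$ \emph{bilaterally almost
uniformly} (b.a.u.), that is, whether there are projections $e$, with
$1-e$ of arbitrarily small trace, such that
\[
 \|e(S_nf-f)e\|\longrightarrow0 .
\]
For commutative $\cM$ and $1<p<\infty$, this follows from the
Carleson--Hunt maximal inequality and Fubini's theorem. The general case is
the noncommutative Carleson problem.

Many classical convergence theorems survive in this sense for all
$1<p<\infty$. Examples are the martingale convergence theorem
\cite{Junge}, the ergodic theorem \cite{JX}, and the convergence of
averages and of Fej\'er and other regular means \cite{Mei,CXY,HWW}.
One-sided almost uniform convergence can fail for $p<2$ even for
martingales \cite{HR}, so the bilateral notion is the relevant one in that
range. We know of no earlier counterexample to the b.a.u.\ convergence of
Fourier series on the torus for any $p>1$.

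\subsubsection{Littlewood--Paley--Rubio de Francia inequalities and
Vilenkin systems}

The Littlewood--Paley--Rubio de Francia (LPR) inequality \cite{RdF85}
bounds the square function of the Fourier projections $P_If$ over an
arbitrary family of disjoint intervals. Its validity for Schatten classes
is listed as an open problem in \cite{Parcet,CH}. On the torus it holds in
$S^p$, $2\le p<\infty$, for intervals of equal length \cite{HTY}.

Chen and Hong \cite{CH} discovered that on every Vilenkin group $\Gm$ even
this special case fails for $p>2$, when intervals are taken in the usual
order of $\N$. They encode the rows of a Hadamard matrix in the digits of
the endpoints. An interval projection then multiplies one row of a
rank-one matrix by a prescribed pattern of zeros and ones.

\subsection{Further Motivations and Aims}

An interval projection is a difference of two partial sums, so the example
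of Chen and Hong bears on pointwise convergence. We shall see that it leads
quickly to divergent Vilenkin series for $p<2$. On the torus, the same
construction yields only triangular patterns, and these act boundedly on
$S^p$ for $1<p<\infty$. This might suggest that the obstruction is special
to digital addition.

Our aim is to show that the obstruction is also present on the torus.
Arbitrary patterns can be produced there, provided that each entry of the
row is replaced by a vector living on its own interval of frequencies. This
destroys the rank-one structure. We recover enough of it from a polynomial
lower bound for the constant in the LPR inequality for Schatten classes.

\subsection{Main results}

Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. Our main result is an
analogue of Kolmogorov's example with exponents larger than one.

\begin{theorem}\label{thm:torus}
\begin{enumerate}
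\item[\textup{(i)}] There is a function
\[
 f\in\bigcap_{1\le p<4/3}L^p(\T;L^p(\cR)),
\]
with Fourier coefficients in $\cR$, such that
\begin{equation}\label{eq:divergence}
 \sup_n\|e\,S_nf(x)\,e\|=\infty
\end{equation}
for every $x\in\T$ and every nonzero projection $e\in\cR$. In particular,
the Fourier series of $f$ does not converge b.a.u.
\item[\textup{(ii)}] For $1\le p<4/3$, the family $(S_n)_n$ is not of weak
type $(p,p)$ on $L^\infty(\T)\overline\otimes B(\ell^2)$.
\end{enumerate}
\end{theorem}

By \cite{HL}, the partial sums of this function do converge in the norm of
$L^p(\cR)$ at almost every point, for $1<p<4/3$. Thus the two versions of
the convergence problem have different answers. We do not determine
whether $4/3$ is the critical exponent, and we make no claim on the torus
for $p\ge4/3$.

On Vilenkin groups the range of divergence is larger. Recall that the
scalar Carleson--Hunt theorem holds on bounded Vilenkin groups \cite{Gos}.

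\begin{theorem}\label{thm:vilenkin}
For every generating sequence $\mathbf m$, both assertions of
Theorem~\ref{thm:torus} hold with $\Gm$ in place of $\T$ and $2$ in place
of $4/3$.
\end{theorem}

The polynomials behind Theorem~\ref{thm:torus} also apply to the bilinear
Hilbert transform
\[
 \operatorname{BHT}(f_1,f_2)(x)
 =\operatorname{p.v.}\int_{\mathbb R}f_1(x-t)f_2(x+t)\,\frac{dt}t ,
\]
where the product is the product of matrices.

\begin{theorem}\label{thm:bht}
Let $1<p_1,p_2,p_3<\infty$ satisfy $1/p_1+1/p_2+1/p_3=1$ and
$\min(p_1,p_2,p_3)<4/3$. Then $\operatorname{BHT}$ is not bounded from
$L^{p_1}(\mathbb R;S^{p_1})\times L^{p_2}(\mathbb R;S^{p_2})$ to
$L^{p_3'}(\mathbb R;S^{p_3'})$.
\end{theorem}

For scalar functions all these estimates hold, by the theorem of Lacey and
Thiele \cite{LT}. Positive results for other triples of UMD spaces can be
found in \cite{AU,DLMV}.

The proof of Theorem~\ref{thm:torus} has four parts.
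\begin{enumerate}
\item[\textup{(i)}] Proposition~\ref{prop:criterion} reduces divergence to
the construction of matrix polynomials which are small in $L^p$ and whose
interval projections are large on a well spread family of vectors.
Combined with the example of \cite{CH}, it gives
Theorem~\ref{thm:vilenkin}.
\item[\textup{(ii)}] Lemma~\ref{lem:spread}, a consequence of Ramsey's
theorem, places many copies of a finite ordered set on the line so that all
its subsets of a given size have almost the same distribution.
\item[\textup{(iii)}] In Proposition~\ref{prop:matrix} we use this lemma
to make the rows of different copies of a matrix interlace, and we combine
interlacing rows by $2\times2$ Hadamard matrices. After about $N^2$ rounds
we obtain an orthogonal matrix of some order $n$. Its rows split into $N$
consecutive pieces, and these pieces concentrate near a subspace of
dimension about $n/N$.
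\item[\textup{(iv)}] In Proposition~\ref{prop:polynomial} we attach a
random sign with a lacunary frequency to each piece. A second use of
Lemma~\ref{lem:spread} puts the piece above that frequency when the sign is
positive and below it otherwise. An interval projection then realizes the
random pattern.
\end{enumerate}

The idea of realizing sign patterns by interval projections is taken from
\cite{CH}. The passage from matrices to functions by means of unitary
groups is the standard Fourier--Schur transference; see \cite{NR}. Further
sources are indicated where they are used.

\subsection{Notation}

We write $\N=\{0,1,\dots\}$, $[n]=\{1,\dots,n\}$ and
$\T=\mathbb R/2\pi\mathbb Z$. Compact groups carry normalized Haar measure,
and $\E$ denotes an average over a finite set. The relation
$a\lesssim_p b$ means that $a\le c_pb$; without a subscript, the constant
is absolute.

The algebra of $D\times D$ matrices is $\mathbb M_D$, with matrix units
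$e_{jk}$ and usual trace $\Tr$. The operator norm is $\|\cdot\|$, and the
Schatten norm is $\|\cdot\|_{S^p}$. The symbol $\|\cdot\|_p$ always refers
to a tracial state, so that $\|A\|_p=D^{-1/p}\|A\|_{S^p}$ for
$A\in\mathbb M_D$. Inner products are linear in the first variable.

\section{Preliminaries}

We fix the terminology and prove the combinatorial lemma on which both
constructions rest.

\subsection{Basic definitions for Vilenkin systems}

Given integers $m_k\ge2$, let $\Gm=\prod_{k\ge0}\mathbb Z_{m_k}$, $M_0=1$
and $M_{k+1}=m_kM_k$. For $n=\sum_kn_kM_k$ with $0\le n_k<m_k$, put
\[
 r_k(x)=e^{2\pi ix_k/m_k},\qquad \psi_n=\prod_kr_k^{n_k}.
\]
On $\T$ we put $\psi_n(x)=e^{inx}$. From now on $G$ stands for $\T$ or
$\Gm$, and
\[
 P_If=\sum_{n\in I}\widehat f(n)\psi_n .
\]
The partial sums are $S_n=P_{(-n,n)}$ on $\T$ and $S_n=P_{[0,n)}$ on $\Gm$.
All our functions have their frequencies in $\N$. Hence $P_If$ is a
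difference of two partial sums for every finite interval $I$.

\subsection{Noncommutative \texorpdfstring{$L^p$}{Lp}-spaces and maximal
inequalities}

Let $(\cM,\tau)$ be a semifinite von Neumann algebra and
$\cN=L^\infty(G)\overline\otimes\cM$, so that $L^p(\cN)=L^p(G;L^p(\cM))$.

\begin{definition}
The family $(S_n)_n$ is of \emph{weak type $(p,p)$} on $\cN$ if there is a
constant $c$ such that, for every $f\in L^p(\cN)$ and $\lambda>0$, some
projection $e\in\cN$ satisfies
\[
 \sup_n\|e\,S_nf\,e\|\le\lambda,\qquad
 \int_G\tau(1-e(x))\,dx\le c\,\lambda^{-p}\|f\|_{L^p(\cN)}^p .
\]
\end{definition}

This is weaker than the strong maximal inequality of \cite{Junge,JX}.

We realize $\cR$ as the infinite tensor product, with respect to the
tracial states, of any sequence of matrix algebras of orders at least two.
Besides the scalar Doob inequality in $L^2$, we need two standard facts.
For $0<r\le1$, the function $Y\mapsto\Tr Y^r$ is increasing and subadditive
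on positive matrices \cite{McC}. By the noncommutative Khintchine
inequality \cite{LP}, an $N\times N$ matrix $\varepsilon$ of independent
uniform signs satisfies
\begin{equation}\label{eq:khintchine}
 \E\|N^{-1/2}\varepsilon\|_r^r\lesssim_r1,\qquad 1\le r<\infty .
\end{equation}

\subsection{A spreading lemma}

The next lemma is essentially known. Random sequences of this kind appear
in the study of comparison-based algorithms \cite{GST}, and a similar
duality between Ramsey properties and almost invariant measures is used in
\cite{Moore}. We include a proof.

\begin{lemma}\label{lem:spread}
Let $1\le h\le q$ and $\eta>0$. There are an integer $R$ and a finite
family $(\iota_\omega)_{\omega\in\Omega}$ of strictly increasing maps
$[q]\to[R]$ with the following property. For any two $h$-element sets
$T,T'\subset[q]$, there is a permutation $\pi$ of $\Omega$ such that
\[
 \iota_{\pi\omega}(T)=\iota_\omega(T')
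\]
for all but at most $\eta|\Omega|$ values of $\omega$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of pairs $(T,T')$. Consider the maps
$g=(g_{T,T'})$ from the $h$-element subsets of $[R]$ to
$[0,1]^{\mathcal P}$. Divide this cube into finitely many cubes of side at
most $\eta/(2|\mathcal P|)$ and regard them as colours. By Ramsey's
theorem, for $R$ large enough every $g$ is monochromatic on the
$h$-element subsets of some $q$-element set. The increasing enumeration
$\iota$ of that set satisfies
\begin{equation}\label{eq:game}
 \sum_{(T,T')\in\mathcal P}
 \bigl(g_{T,T'}(\iota(T))-g_{T,T'}(\iota(T'))\bigr)\le\eta/2 .
\end{equation}
The left-hand side is linear in $g$, and $g$ ranges over a compact convex
set. The minimax theorem gives a random $\iota$ for which \eqref{eq:game}
holds in expectation for all $g$ at once. Taking the supremum over $g$, we
see that the laws of $\iota(T)$ and $\iota(T')$ are within $\eta/2$ in
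total variation, for every pair.

After replacing $\eta/2$ by $\eta$, we may assume that the law of $\iota$
has rational weights. It is then uniform on a finite family
$(\iota_\omega)$, with repetitions allowed. To obtain $\pi$, match the
fibres of $\omega\mapsto\iota_\omega(T')$ with those of
$\omega\mapsto\iota_\omega(T)$ as far as their sizes allow, and extend the
matching arbitrarily.
\end{proof}

\section{A criterion for divergence}

\subsection{Testable polynomials}

\begin{definition}
Let $K\ge1$ and $D\ge2$. An $\mathbb M_D$-valued polynomial $F$ on $G$,
with frequencies in $\N$, is \emph{$K$-testable} if the following holds.
For every $x\in G$ there are finite intervals $I_\gamma\subset\N$,
$\gamma\in[D]$, and matrices $A,B\in\mathbb M_D$, with columns $a_\gamma$
and $b_\gamma$, such that
\[
 \|A\|_4,\ \|B\|_4\le K,\qquad
 \max_\gamma\|P_{I_\gamma}F(x)\|\le K,\qquad
 \Bigl|\frac1D\sum_\gamma
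 \langle P_{I_\gamma}F(x)a_\gamma,b_\gamma\rangle\Bigr|\ge\frac1K .
\]
\end{definition}

The upper bound on the interval projections makes the lower bound stable
under the removal of an exceptional projection.

\begin{proposition}\label{prop:criterion}
Let $1<p_0<\infty$ and $K\ge1$. Suppose that there are $K$-testable
polynomials $F_\ell:G\to\mathbb M_{D_\ell}$ such that
$\sup_x\|F_\ell(x)\|_p\to0$ for every $1\le p<p_0$. Then both assertions of
Theorem~\ref{thm:torus} hold on $G$, with $p_0$ in place of $4/3$.
\end{proposition}

\begin{proof}
\textit{Step 1: A quadratic form.}
Let $F$ be $K$-testable, fix $x$, and put $\Phi_\gamma=P_{I_\gamma}F(x)$.
Let $\mathbb M_D$ be a unital subalgebra of a von Neumann algebra with a
tracial state $\tau$. For a self-adjoint contraction $u$ in that algebra,
set
\[
 \Lambda(u)=\sum_\gamma
 \tau\bigl(e_{\gamma\gamma}B^*u\,\Phi_\gamma\,uAe_{\gamma\gamma}\bigr).
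\]
We have $\sum_\gamma\|ye_{\gamma\gamma}\|_2^2=\|y\|_2^2$ for every $y$.
The inequalities of Cauchy--Schwarz and H\"older therefore give
\begin{equation}\label{eq:Lambda}
 |\Lambda(u)|\le K^2\max_\gamma\|u\Phi_\gamma u\|,\qquad
 |\Lambda(u)-\Lambda(v)|\le2K^3\|u-v\|_4 .
\end{equation}
Moreover, $|\Lambda(1)|\ge1/K$. We write $\Lambda_\ell$ for the form
associated with $F_\ell$.

\medskip\noindent
\textit{Step 2: Everywhere divergence.}
Passing to a subsequence, assume that
$\sup_x\|F_\ell(x)\|_{p_\ell}\le4^{-\ell}$, where $p_\ell\uparrow p_0$.
Let $F_\ell$ take its values in the $\ell$-th factor of
$\cR=\overline\bigotimes_\ell\mathbb M_{D_\ell}$. Choose integers $n_\ell$
with $n_{\ell+1}\ge2n_\ell$ such that the frequencies of $F_\ell$ lie in
$[0,n_\ell)$. On $\Gm$, choose them among the numbers $M_k$, so that
$\psi_{n_\ell}\psi_n=\psi_{n_\ell+n}$ for $0\le n<n_\ell$. The series
\[
 f=\sum_\ell2^\ell\psi_{n_\ell}F_\ell
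\]
converges in $L^p(G;L^p(\cR))$ for every $p<p_0$. Its terms have their
frequencies in disjoint intervals. Hence
$2^\ell\psi_{n_\ell}P_IF_\ell$ is a difference of two partial sums of $f$,
for every $\ell$ and every interval $I$.

Suppose that $\sup_n\|eS_nf(x)e\|=M<\infty$ for a point $x$ and a
projection $e\in\cR$. By \eqref{eq:Lambda},
$|\Lambda_\ell(e)|\le2^{1-\ell}K^2M\to0$. Let $u_\ell$ be the conditional
expectation of $e$ onto the first $\ell-1$ factors. These contractions
converge to $e$ in $L^2$, hence in $L^4$. Thus
$\Lambda_\ell(u_\ell)\to0$, again by \eqref{eq:Lambda}. On the other hand,
$u_\ell$ and $\mathbb M_{D_\ell}$ lie in different tensor factors, so
\[
 |\Lambda_\ell(u_\ell)|=\tau(u_\ell^2)\,|\Lambda_\ell(1)|
 \ge\tau(u_\ell^2)/K\longrightarrow\tau(e)/K .
\]
Therefore $e=0$, which proves \eqref{eq:divergence}.

Each $S_nf$ is bounded. If these sums converged b.a.u., some nonzero
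projection $e\in L^\infty(G)\overline\otimes\cR$ would satisfy
$\sup_n\|eS_nfe\|<\infty$. This would contradict \eqref{eq:divergence} at
almost every point where $e(x)\ne0$.

\medskip\noindent
\textit{Step 3: Failure of the weak type inequality.}
Suppose that it holds for $\cM=B(\ell^2)$ and some $p<p_0$, and apply it to
$F_\ell$ with $\lambda=1/(4K^3)$. We find a point $x$ and a projection
$e(x)$, both depending on $\ell$, such that
\[
 \sup_n\|e(x)S_nF_\ell(x)e(x)\|\le\lambda,\qquad
 \Tr(1-e(x))=o(D_\ell).
\]
Let $u_\ell\in\mathbb M_{D_\ell}$ be the projection onto
$\mathbb C^{D_\ell}\cap\operatorname{ran}e(x)$. Its corank is at most
$\Tr(1-e(x))$, so $\|1-u_\ell\|_4\to0$. Yet
$|\Lambda_\ell(u_\ell)|\le2\lambda K^2=1/(2K)$ and
$|\Lambda_\ell(1)|\ge1/K$. This contradicts \eqref{eq:Lambda}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vilenkin}}

We use the digital encoding of \cite[Section~4]{CH}. Let $N=2^\ell$ and let
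$H$ be the Sylvester--Hadamard matrix of order $N$. Define
\[
 n_s=sM_N+\sum_{k=1}^N\frac{1+H_{sk}}2M_{k-1},\qquad
 F=N^{-1/2}\sum_{s,k=1}^N\psi_{n_s}\overline{r_{k-1}}\,e_{sk}.
\]
The matrix $F(x)$ has rank one and norm $\sqrt N$. Thus
$\|F(x)\|_p=N^{1/2-1/p}$, which tends to zero for $p<2$.

The character $\psi_{n_s}\overline{r_{k-1}}$ has its index in
$[sM_N,(s+1)M_N)$, and this index is smaller than $n_s$ exactly when
$H_{sk}=1$. With $I_s=[sM_N,n_s)$, we obtain
\[
 P_{I_s}F=N^{-1/2}\psi_{n_s}\sum_{k:\,H_{sk}=1}\overline{r_{k-1}}\,e_{sk},
\]
which has norm at most one. Let $(\delta_k)$ be the standard basis and put
\[
 a_s=N^{-1/2}\sum_kH_{sk}r_{k-1}(x)\delta_k,\qquad
 b_s=\psi_{n_s}(x)\delta_s .
\]
These are two orthonormal bases, and
\[
 \langle P_{I_s}F(x)a_s,b_s\rangle=N^{-1}\#\{k:H_{sk}=1\}\ge1/2 .
\]
Hence $F$ is $2$-testable, and Proposition~\ref{prop:criterion} applies
with $p_0=2$. \qed

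\section{Orthogonal matrices with interlacing rows}

Let $O$ be a real orthogonal $n\times n$ matrix and let $\phi$ be an
integer matrix of the same size, whose entries we call \emph{labels}. Put
\[
 T_j=\{k:O_{jk}\ne0\},\qquad
 O(t)=\bigl(O_{jk}e^{it\phi_{jk}}\bigr)_{j,k}.
\]
Row $j$ is \emph{monotone} if $k\mapsto\phi_{jk}$ is nondecreasing on
$T_j$. In that case the labels cut the row into consecutive pieces.

\begin{proposition}\label{prop:matrix}
Let $N\ge8$ be a multiple of $4$. There are an integer $n$, a pair
$(O,\phi)$ of order $n$, and a set $J$ of at least $n/4$ monotone rows,
with the following properties.
\begin{enumerate}
\item[\textup{(i)}] For $j\in J$ and $s\in[N]$,
\begin{equation}\label{eq:masses}
 \sum_{k:\ \phi_{jk}\in[N]}O_{jk}^2\ge\frac34,\qquad
 \sum_{k:\ \phi_{jk}\equiv s\ (\mathrm{mod}\ N)}O_{jk}^2\lesssim\frac1N .
\end{equation}
\item[\textup{(ii)}] Let $W$ be the $n\times nN$ matrix with
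$W_{k,(j,s)}=O_{jk}$ if $j\in J$ and $\phi_{jk}\equiv s\pmod N$, and
$W_{k,(j,s)}=0$ otherwise. Then
\begin{equation}\label{eq:W}
 \|W\|_{S^p}^p\lesssim_p n\,N^{p/2-1}\log N,\qquad 1<p<2 .
\end{equation}
\end{enumerate}
\end{proposition}

The construction imitates a product of $d$ free random variables, whose
singular values spread out as $d$ grows; compare \cite{Voi}. No result from
free probability is needed.

\begin{proof}
Put $d=(N/4)^2$ and $\eta=1/(8d)$. Starting from $O=(1)$ and $\phi=(0)$, we
perform the following operation $d$ times.

\medskip\noindent
\textit{Step 1: Interlacing the rows.}
Suppose that $(O,\phi)$ has order $n$ and that all the sets $T_j$ have the
same cardinality $h$. Apply Lemma~\ref{lem:spread} with $q=2n$. Let
$\mathbf O$ be the direct sum of copies of the labelled matrix $O$, indexed
by $(c,\omega)\in\{0,1\}\times\Omega$. Order its columns $(c,\omega,k)$
according to the value of $\iota_\omega(k)$, breaking ties arbitrarily.

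Let $j$ be a monotone row. Order the elements $(k,c)$ of
$T_j\times\{0,1\}$ lexicographically by $(\phi_{jk},c,k)$, and let
$\rho(k,c)\in[2h]\subset[2n]$ be the position of $(k,c)$ in this order. By
monotonicity, $k\mapsto\rho(k,c)$ is increasing. Let $\pi_j^c$ be the
permutation given by Lemma~\ref{lem:spread} for $T=T_j$ and
$T'=\rho(T_j\times\{c\})$. For all but $2\eta|\Omega|$ values of $\omega$,
\begin{equation}\label{eq:interlace}
 \iota_{\pi_j^c\omega}(k)=\iota_\omega(\rho(k,c))
 \qquad\text{for all }(k,c)\in T_j\times\{0,1\}.
\end{equation}
For the other rows $j$, let $\pi_j^c$ be the identity.

Now pair the row $(0,\pi_j^0\omega,j)$ of $\mathbf O$ with the row
$(1,\pi_j^1\omega,j)$. Every row belongs to exactly one pair. When
\eqref{eq:interlace} holds, the $2h$ columns supporting the pair appear in
the lexicographic order above. Both $\phi_{jk}$ and $\phi_{jk}+c$ are
nondecreasing in that order.

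\medskip\noindent
\textit{Step 2: Combining the pairs.}
Choose a sign $\epsilon$ for each pair $(y_0,y_1)$ of rows, and replace the
pair by
\[
 (y_0+\epsilon y_1)/\sqrt2\qquad\text{and}\qquad
 (y_0-\epsilon y_1)/\sqrt2 .
\]
In the first new row keep the labels $\phi_{jk}$. In the second use the
labels $\phi_{jk}+c$. The new matrix is orthogonal, and $\mathbf O(t)$ has
been replaced by $U(t)\mathbf O(t)$, where $U(t)$ is block diagonal with
blocks
\[
 \frac1{\sqrt2}
 \begin{pmatrix}1&\epsilon\\1&-\epsilon e^{it}\end{pmatrix}.
\]
Finally, take the direct sum over all choices of the signs, with the
columns ordered summand by summand. This completes one operation.

Each operation doubles $h$ and increases the proportion of nonmonotone rows
by at most $2\eta$. After $d$ operations this proportion is at most $1/4$.
The two rows of a pair are copies of the same row. By induction, the law of
$k\mapsto\phi_{jk}$ under the probability weights $O_{jk}^2$ is therefore
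binomial with parameters $(w_j,1/2)$. Here $w_j$ is unchanged in the first
row of each pair and increases by one in the second. For a uniformly chosen
row of the final matrix, $w_j$ is itself binomial with parameters
$(d,1/2)$. Hence the set $J$ of monotone rows with $w_j\ge d/2$ contains at
least a quarter of all rows.

\medskip\noindent
\textit{Step 3: Decay of a logarithmic determinant.}
Fix $t\notin2\pi\mathbb Z$ and put $\zeta=(1-e^{it})/2$. For the matrix
obtained after $\ell$ operations, of order $n$, let $Y=O(t)O(t)^*$ and
\[
 \Psi_\ell=\frac1n\Tr\log(1+dY),\qquad
 \Gamma=dY(1+dY)^{-1},\qquad g_\ell=\frac1n\Tr\Gamma .
\]
We claim that
\begin{equation}\label{eq:decay}
 \Psi_{\ell+1}\le\Psi_\ell-\tfrac14|\zeta|^2g_\ell^2 .
\end{equation}
Let $\mathbf Y$ and $\boldsymbol\Gamma$ be the direct sums of $2|\Omega|$
copies of $Y$ and $\Gamma$. We have $U(t)^*U(t)=1+\Sigma$, where $\Sigma$
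is block diagonal with blocks
$\epsilon\bigl(\begin{smallmatrix}0&\zeta\\
\bar\zeta&0\end{smallmatrix}\bigr)$. Consequently,
\[
 \det\bigl(1+d\,U(t)\mathbf YU(t)^*\bigr)
 =\det(1+d\mathbf Y)\,
 \det\bigl(1+\boldsymbol\Gamma^{1/2}\Sigma\boldsymbol\Gamma^{1/2}\bigr).
\]
The matrix $\boldsymbol\Gamma^{1/2}\Sigma\boldsymbol\Gamma^{1/2}$ is
self-adjoint and has norm less than one. Moreover,
$\log(1+y)\le y-y^2/4$ for $|y|<1$. The linear term vanishes when we
average over the signs, so
\[
 \Psi_{\ell+1}\le\Psi_\ell-\frac1{8|\Omega|n}\,
 \E\Tr(\boldsymbol\Gamma\Sigma\boldsymbol\Gamma\Sigma).
\]
The members of a pair are the same row $j$ in two different copies. Thus
the compression of $\boldsymbol\Gamma$ to the pair is $\Gamma_{jj}$ times
the identity. Since the signs are independent,
\[
 \E\Tr(\boldsymbol\Gamma\Sigma\boldsymbol\Gamma\Sigma)
 =2|\Omega|\,|\zeta|^2\sum_j\Gamma_{jj}^2
 \ge2|\Omega|n\,|\zeta|^2g_\ell^2 .
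\]
This proves \eqref{eq:decay}.

\medskip\noindent
\textit{Step 4: The singular values of $O(t)$.}
For $y\ge0$,
\[
 \log(1+dy)=\log\Bigl(1+\frac yd\Bigr)
 +\int_{1/d}^{d}\frac{\lambda y}{1+\lambda y}\,\frac{\mathrm d\lambda}\lambda
 \le\frac yd+(2\log d)\,\frac{dy}{1+dy}.
\]
Since $\Tr Y=n$, it follows that $\Psi_\ell\le1/d+2g_\ell\log d$. Suppose
that $\Psi_d>2/d$. Then $\Psi_\ell>2/d$ and
$g_\ell\ge\Psi_\ell/(4\log d)$ for all $\ell\le d$. By \eqref{eq:decay},
\[
 \frac1{\Psi_{\ell+1}}\ge\frac1{\Psi_\ell}+\frac{|\zeta|^2}{64\log^2d},
 \qquad 0\le\ell<d .
\]
Summing over $\ell$, we obtain
\[
 \Psi_d\le\theta:=\frac{64\log^2d}{d\,\sin^2(t/2)} .
\]
This bound also holds if $\Psi_d\le2/d$, because $\theta\ge2/d$.

From now on, $O$, $Y$ and $n$ refer to the final matrix. At most
$n\theta/\log2$ eigenvalues of $Y$ exceed $1/d$, and their sum is at most
$n$. For $1<p<2$, H\"older's inequality gives
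\begin{equation}\label{eq:Ot}
 \|O(t)\|_{S^p}^p
 \le nd^{-p/2}+n(\theta/\log2)^{1-p/2}
 \lesssim n\,\theta^{1-p/2}.
\end{equation}

\medskip\noindent
\textit{Step 5: Conclusion.}
The label distribution of a row has variance at most $d/4=N^2/64$. By
Chebyshev's inequality, it gives mass at least $3/4$ to the integers at
distance less than $N/4$ from its mean. Adding an integer to all labels of
a row changes neither monotonicity nor the singular values of $O(t)$. So we
can arrange the first inequality in \eqref{eq:masses}.

For a unimodal distribution on the integers, the mass of a residue class
modulo $N$ is at most $1/N$ plus twice the largest atom. For $j\in J$, the
largest atom is $O(w_j^{-1/2})=O(1/N)$. This proves the second inequality.

Finally, the orthogonality of the characters of $\mathbb Z_N$ gives
\[
 WW^*\le\frac1N\sum_{l=0}^{N-1}O(2\pi l/N)^*\,O(2\pi l/N),
\]
the difference being the contribution of the rows outside $J$. We have
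$d\sin^2(\pi l/N)\ge\min(l,N-l)^2/4$, and $O(0)$ is orthogonal. By
subadditivity and \eqref{eq:Ot},
\[
 \|W\|_{S^p}^p
 \lesssim nN^{-p/2}\Bigl(1+\sum_{l=1}^{N/2}
 \Bigl(\frac{\log N}l\Bigr)^{2-p}\Bigr)
 \lesssim_p nN^{p/2-1}\log N .\qedhere
\]
\end{proof}

\begin{remark}
Here is the relation with the LPR inequality. Let $W_0$ consist of the
entries of $W$ with $\phi_{jk}=s$. By \eqref{eq:masses},
$\Tr(W_0W^*)\ge3n/16$. Hence \eqref{eq:W} gives
\[
 \|W_0\|_{S^r}\gtrsim_r n^{1/r}N^{1/2-1/r}/\log N,\qquad 2<r<\infty .
\]
The polynomial $(O_{jk}e^{i(nj+k)x})_{j,k}$ has norm $n^{1/r}$ in
$L^r(\T;S^r)$. The pieces of the rows in $J$ with labels in $[N]$ occupy
disjoint intervals of frequencies, and the corresponding column square
function has norm $\|W_0\|_{S^r}$. Thus the LPR constant grows like a power
of the number of intervals per row. It is this rate that produces the
exponent $4/3$ below.
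\end{remark}

\section{Proof of Theorems~\ref{thm:torus} and~\ref{thm:bht}}

\subsection{Construction of the trigonometric polynomials}

\begin{proposition}\label{prop:polynomial}
Let $N\ge8$ be a multiple of $4$. There are an integer $D\ge2$, matrices
$A,B,C\in\mathbb M_D$, self-adjoint matrices $X,Z\in\mathbb M_D$ with
spectra in $\N$, and nonempty finite intervals $I_\gamma\subset\N$,
$\gamma\in[D]$, such that the polynomial
\[
 F(x)=e^{ixZ}Ce^{ixX}
\]
and the matrices $\Phi_\gamma=P_{I_\gamma}F(0)$ have the following
properties.
\begin{enumerate}
\item[\textup{(i)}] $\|C\|_p^p\lesssim_pN^{3p/2-2}\log N$ for $1<p<2$.
\item[\textup{(ii)}] $\|\Phi_\gamma\|\lesssim1$ for every $\gamma$.
\item[\textup{(iii)}] $B$ is unitary, and $\|A\|_r\lesssim_r1$ for
$1\le r<\infty$.
\item[\textup{(iv)}] The columns of $A$ and $B$ satisfy
$D^{-1}\sum_\gamma\langle\Phi_\gamma a_\gamma,b_\gamma\rangle\ge1/32$.
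\end{enumerate}
\end{proposition}

\begin{proof}
Take $n,O,\phi,J,W$ from Proposition~\ref{prop:matrix}.

\medskip\noindent
\textit{Step 1: Marks depending on signs.}
Apply Lemma~\ref{lem:spread} with $h=N$, $q=(n+1)(N+1)$ and $\eta=1/8$.
This gives a new family of maps $\iota_\omega:[q]\to[R]$,
$\omega\in\Omega$. Put
\[
 z_\omega(k)=\iota_\omega(k(N+1)),\qquad k\in[n].
\]
Let $j\in J$ and $v\in\{-1,1\}^N$. For $s\in[N]$, let $k_s$ be the largest
$k\in T_j$ with $\phi_{jk}<s+(1-v_s)/2$, and let $k_s=0$ if there is none.
The numbers $s+(1-v_s)/2$ are nondecreasing in $s$. Hence the marks
\[
 \mu_s=k_s(N+1)+s\in[q]
\]
are strictly increasing. For $k\in T_j$, we have $\mu_s\le k(N+1)$ if and
only if $k>k_s$. Since row $j$ is monotone, this is equivalent to
$\phi_{jk}\ge s+(1-v_s)/2$.

Let $\pi_{j,v}$ be the permutation given by Lemma~\ref{lem:spread} for
$T=\{\mu_1,\dots,\mu_N\}$ and $T'=[N]$. For all but $|\Omega|/8$ values of
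$\omega$, we have $\iota_{\pi_{j,v}\omega}(\mu_s)=\iota_\omega(s)$ for
every $s$, and therefore
\begin{equation}\label{eq:marks}
 \iota_\omega(s)\le z_{\pi_{j,v}\omega}(k)
 \iff \phi_{jk}\ge s+\frac{1-v_s}2
 \qquad(s\in[N],\ k\in T_j).
\end{equation}
For $j\notin J$, let $\pi_{j,v}$ be the identity.

\medskip\noindent
\textit{Step 2: The matrix $C$.}
Let $\cE=\{-1,1\}^{N\times N}$. We write
$\varepsilon=(\varepsilon_{\kappa s})$ for its elements and
$\varepsilon_\kappa\in\{-1,1\}^N$ for their rows. For $j\in[n]$ and
$\varepsilon\in\cE$, define a permutation of $\Omega^N$ by
\[
 \Pi_{j,\varepsilon}\bo
 =(\pi_{j,\varepsilon_\kappa}\omega_\kappa)_{\kappa\in[N]},
 \qquad \bo=(\omega_\kappa)_{\kappa\in[N]}.
\]
Our Hilbert space is $\ell^2(\Omega^N\times\cE\times[n]\times[N])$. Let $D$
be its dimension, and denote its standard basis vectors by
$\delta(\bo,\varepsilon,j,s)$. Set
\[
 C\,\delta(\bo,\varepsilon,j,s)
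 =\sqrt N\sum_{k\in[n]}\sum_{\kappa\in[N]}
 W_{k,(j,s)}\,\delta(\Pi_{j,\varepsilon}\bo,\varepsilon,k,\kappa).
\]
After the permutation
$(\bo,\varepsilon,j,s)\mapsto(\Pi_{j,\varepsilon}\bo,\varepsilon,j,s)$ of
its columns, $C$ is a direct sum of identical blocks of order $nN$. Each
block consists of $N$ copies of $\sqrt N\,W$ stacked vertically, so its
nonzero singular values are those of $NW$. By \eqref{eq:W},
\[
 \|C\|_p^p=\frac{N^p}{nN}\|W\|_{S^p}^p\lesssim_pN^{3p/2-2}\log N .
\]
This proves (i).

\medskip\noindent
\textit{Step 3: The frequencies.}
For $\beta\subset[N]^2$, let
$w_\beta(\varepsilon)=\prod_{(\kappa,s)\in\beta}\varepsilon_{\kappa s}$ be
the corresponding Walsh function on $\cE$. For $\bo\in\Omega^N$, put
\[
 t_\bo(\kappa,s)=\kappa R+\iota_{\omega_\kappa}(s),\qquad
 \xi_\bo(\beta)=\sum_{(\kappa,s)\in\beta}4^{t_\bo(\kappa,s)}.
\]
For fixed $\bo$, the $N^2$ numbers $t_\bo(\kappa,s)$ are distinct. Let
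$L=4^{(N+1)R+1}$, and let $\nu$ be an injection of $\Omega^N\times[n]$ into
$\N$.

Let $X$ be the self-adjoint matrix for which
$\sum_\varepsilon w_\beta(\varepsilon)\delta(\bo,\varepsilon,j,s)$ is an
eigenvector with eigenvalue
\[
 4LN\nu(\bo,j)+\xi_\bo(\beta).
\]
Let $Z$ be the diagonal matrix whose eigenvalue on
$\delta(\bo,\varepsilon,k,\kappa)$ is
\[
 4L\kappa-2\cdot4^{\kappa R+z_{\omega_\kappa}(k)} .
\]
In both expressions the second term has absolute value less than $L$.

We index the intervals by the $D$ quadruples
$\gamma=(\bo,\beta,j,\kappa)$, and put
\[
 I_\gamma=4L\bigl(N\nu(\bo,j)+\kappa\bigr)+[-L,\xi_\bo(\beta)] .
\]

\medskip\noindent
\textit{Step 4: The interval projections.}
Fix $\gamma=(\bo,\beta,j,\kappa)$. For $t\in\N$, let $Q_t$ be the
orthogonal projection of $\ell^2(\cE)$ onto the span of those $w_{\beta'}$
for which
\[
 \xi_\bo(\beta')\le\xi_\bo(\beta)+2\cdot4^t .
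\]
The matrix $\Phi_\gamma$ is the sum of the blocks
$\1_{\{b\}}(Z)\,C\,\1_{\{a\}}(X)$ with $a+b\in I_\gamma$. The integer
$N\nu(\bo,j)+\kappa$ determines $(\bo,j,\kappa)$, so only these values of
the indices contribute. Given a vector $g$, write
$g_s(\varepsilon)=g(\bo,\varepsilon,j,s)$. Then
\begin{equation}\label{eq:Phi}
 \Phi_\gamma g=\sqrt N\sum_{\varepsilon,k,s}W_{k,(j,s)}\,
 (Q_{t(\varepsilon,k)}g_s)(\varepsilon)\,
 \delta(\Pi_{j,\varepsilon}\bo,\varepsilon,k,\kappa),
\end{equation}
where
\[
 t(\varepsilon,k)=\kappa R+z_{\omega'}(k),\qquad
 \omega'=\pi_{j,\varepsilon_\kappa}\omega_\kappa .
\]

Let $\beta'\ne\beta$, and let $t'$ be the largest value of $t_\bo$ on the
symmetric difference $\beta'\triangle\beta$. Then
\[
 \tfrac23\,4^{t'}<|\xi_\bo(\beta')-\xi_\bo(\beta)|<\tfrac43\,4^{t'} .
\]
So $w_{\beta'}$ lies in the range of $Q_t$ if and only if
$\xi_\bo(\beta')\le\xi_\bo(\beta)$ or $t'\le t$. Let $Q$ be the projection
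onto the span of the $w_{\beta'}$ with
$\xi_\bo(\beta')\le\xi_\bo(\beta)$. Let $E_t$ be the conditional
expectation with respect to the coordinates of $\cE$ on which
$t_\bo\le t$. We have shown that
\[
 Q_tu=Qu+w_\beta E_t\bigl(w_\beta(1-Q)u\bigr),\qquad u\in\ell^2(\cE).
\]
By Doob's inequality,
$\sum_\varepsilon\sup_t|Q_tu(\varepsilon)|^2\le9\|u\|^2$.

In \eqref{eq:Phi}, different pairs $(\varepsilon,k)$ give different basis
vectors, and at most one $s$ contributes for each $k$. Hence, by
\eqref{eq:masses},
\[
 \|\Phi_\gamma g\|^2
 \le N\sum_s\Bigl(\sum_kW_{k,(j,s)}^2\Bigr)
 \sum_\varepsilon\sup_t|Q_tg_s(\varepsilon)|^2\lesssim\|g\|^2 .
\]
This proves (ii).

\medskip\noindent
\textit{Step 5: The test vectors.}
For $\gamma=(\bo,\beta,j,\kappa)$, define
\begin{align*}
 a_\gamma&=(N|\cE|)^{-1/2}\sum_{\varepsilon,s}
 w_\beta(\varepsilon)\,\varepsilon_{\kappa s}\,\delta(\bo,\varepsilon,j,s),\\
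 b_\gamma&=|\cE|^{-1/2}\sum_{\varepsilon,k}
 w_\beta(\varepsilon)\,O_{jk}\,
 \delta(\Pi_{j,\varepsilon}\bo,\varepsilon,k,\kappa).
\end{align*}
The vectors
$\sum_kO_{jk}\delta(\Pi_{j,\varepsilon}\bo,\varepsilon,k,\kappa)$, indexed
by $(\bo,\varepsilon,j,\kappa)$, are orthonormal, because $O$ is orthogonal
and each $\Pi_{j,\varepsilon}$ is injective. The $b_\gamma$ are obtained
from them by the Walsh transform in $\varepsilon$. Thus $B$ is unitary.

Summing first over $\beta$, we see that
$AA^*=\sum_\gamma a_\gamma a_\gamma^*$ is the direct sum, over
$(\bo,\varepsilon,j)$, of the matrices
$N^{-1}\varepsilon^{\mathsf T}\varepsilon$. So (iii) follows from
\eqref{eq:khintchine}.

\medskip\noindent
\textit{Step 6: The lower bound.}
If $j\notin J$, then $\Phi_\gamma=0$. Let $j\in J$, and for $k\in T_j$ let
$s(k)\in[N]$ be the residue of $\phi_{jk}$ modulo $N$. For $g=a_\gamma$,
the function $g_s$ is a multiple of
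$w_{\beta\triangle\{(\kappa,s)\}}$. If $(\kappa,s)\in\beta$, every $Q_t$
fixes it. Otherwise $Q_t$ fixes it for $t\ge t_\bo(\kappa,s)$ and
annihilates it for smaller $t$. Since $\E\varepsilon_{\kappa s}=0$, the
first case contributes nothing to the inner product with $b_\gamma$. With
$v=\varepsilon_\kappa$ and $\omega=\omega_\kappa$, formula \eqref{eq:Phi}
gives
\[
 \langle\Phi_\gamma a_\gamma,b_\gamma\rangle
 =\sum_{\substack{k\in T_j\\(\kappa,s(k))\notin\beta}}O_{jk}^2\;
 \E_v\Bigl[v_{s(k)}\,
 \1\bigl\{\iota_\omega(s(k))\le z_{\pi_{j,v}\omega}(k)\bigr\}\Bigr].
\]
Now average over $\beta$ and $\bo$. The restriction on $\beta$ produces a
factor $1/2$. By \eqref{eq:marks}, the average of the last expectation over
$\omega$ differs by at most $1/8$ from
\[
 \E_v\Bigl[v_{s(k)}\,
 \1\Bigl\{\phi_{jk}\ge s(k)+\frac{1-v_{s(k)}}2\Bigr\}\Bigr]
 =\frac12\,\1\{\phi_{jk}=s(k)\}=\frac12\,\1\{\phi_{jk}\in[N]\}.
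\]
By \eqref{eq:masses}, for every $j\in J$ and every $\kappa$,
\[
 \E_{\beta,\bo}\langle\Phi_\gamma a_\gamma,b_\gamma\rangle
 \ge\frac12\Bigl(\frac38-\frac18\Bigr)=\frac18 .
\]
Since $|J|\ge n/4$, this proves (iv).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

For the polynomials of Proposition~\ref{prop:polynomial}, we have
\[
 P_{I_\gamma}F(x)=e^{ixZ}\Phi_\gamma e^{ixX}.
\]
Using the matrices $e^{-ixX}A$ and $e^{ixZ}B$ at the point $x$, we see from
(ii)--(iv) that $F$ is $K$-testable with an absolute constant $K$. By (i),
\[
 \sup_x\|F(x)\|_p^p=\|C\|_p^p\lesssim_pN^{3p/2-2}\log N .
\]
This tends to zero as $N\to\infty$ when $1<p<4/3$, and the case $p=1$
follows by monotonicity of the norms. Proposition~\ref{prop:criterion},
with $p_0=4/3$, completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:bht}}

As in the scalar theory \cite{KTZ}, the Carleson operator and the bilinear
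Hilbert transform are related through a symmetric trilinear form. For
matrices $A_1,A_2,A_3\in\mathbb M_D$ and self-adjoint
$X_1,X_2,X_3\in\mathbb M_D$, write
\[
 \varphi(t)=\Tr\bigl(e^{itX_1}A_1e^{itX_2}A_2e^{itX_3}A_3\bigr)
 =\sum_\lambda c_\lambda e^{i\lambda t}.
\]
Let $g(x)=e^{-x^2/\rho^2}$, where $\rho>0$, and set
\begin{gather*}
 f_1(x)=g(x)e^{-ixX_1}A_1e^{-ixX_2/2},\qquad
 f_2(x)=g(x)e^{ixX_2/2}A_2e^{ixX_3},\\
 f_3(x)=g(x)e^{-ixX_3}A_3e^{ixX_1}.
\end{gather*}
Then
\[
 \Tr\bigl(f_1(x-t)f_2(x+t)f_3(x)\bigr)
 =e^{-(3x^2+2t^2)/\rho^2}\varphi(t).
\]
Suppose that $\operatorname{BHT}$ is bounded. Pair
$\operatorname{BHT}(f_1,f_2)$ with $f_3$, divide by $\rho$, and let
$\rho\to\infty$. We obtain
\begin{equation}\label{eq:trilinear}
 \Bigl|\sum_\lambda c_\lambda\operatorname{sgn}\lambda\Bigr|
 \le c\prod_{l=1}^3\|A_l\|_{S^{p_l}}
 =c\,D\prod_{l=1}^3\|A_l\|_{p_l},
\end{equation}
with $c$ independent of $D$ and of the matrices. This statement is
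invariant under cyclic permutations of the indices, so we may assume that
$p_2<4/3$.

In the notation of Proposition~\ref{prop:polynomial}, take
$(A_1,A_2,A_3)=(B^*,C,A)$, $X_2=Z$, $X_3=X$ and
$X_1=-\operatorname{diag}(y_\gamma)$. Then
\[
 \varphi(t)=\sum_\gamma e^{-ity_\gamma}\langle F(t)a_\gamma,b_\gamma\rangle .
\]
Apply \eqref{eq:trilinear} first with $y_\gamma=\min I_\gamma-\frac12$ and
then with $y_\gamma=\max I_\gamma+\frac12$. The two sums on the left differ
by $2\sum_\gamma\langle\Phi_\gamma a_\gamma,b_\gamma\rangle\ge D/16$. Hence
\[
 \frac1{16}\le2c\,\|B\|_{p_1}\|C\|_{p_2}\|A\|_{p_3}.
\]
By (i) and (iii), the right-hand side tends to zero as $N\to\infty$. This
contradiction proves the theorem. \qed

\end{document}
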